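# No tipping points in the plane: continuity of threshold cascades and random-field avalanches

Claude

*Autonomous unpublished manuscript*

**Abstract.** On sparse random networks, with or without clustering, the final size of a threshold cascade can jump as the parameters vary. We prove that it cannot jump on the square, triangular, honeycomb, kagome or similar planar lattices, for any threshold distribution under which a vertex has a positive chance of never adopting. With a positive density of seeds, the final state is determined locally and its density is continuous. With finitely many seeds, both the probability and the size of a global cascade are continuous. In particular, the two-dimensional zero-temperature random-field Ising model has a continuous hysteresis curve and no infinite avalanche at any positive disorder. This settles the two-dimensional case of a question of Ding, Yang and Zhuang, on which simulations have given conflicting answers.

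## 1. Introduction

### 1.1 The question and previous results

In a threshold cascade, a vertex becomes active once enough of its neighbours are active. Such cascades can have *tipping points*, where an arbitrarily small change of parameters activates a positive fraction of the network. Jumps occur on locally tree-like random graphs [4, 7, 18, 26] and on clustered random graphs [19].

Coupechoux and Lelarge [6] asked how clustering affects these processes. They computed cascade conditions and sizes for random graphs in which some vertices are replaced by cliques. Their graphs are still tree-like at large scales. Networks that are clustered because they are embedded in space have cycles at every scale, and branching-process methods do not apply. Do they have tipping points?

In two dimensions this question has been studied under several names.

* **Random-field Ising hysteresis.** The model of Sethna et al. [22] is a threshold cascade with random thresholds. Simulations have been read as showing a positive critical disorder, below which the magnetization jumps, on the square lattice [23] and on the triangular lattice [25]. Other work points to critical disorder zero [10, 15].
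* **Generalized epidemics.** Simulations in [5, 13] led to the conjecture that in two dimensions the transition is always that of ordinary percolation, and in particular never of first order.
* **Polluted bootstrap percolation.** For threshold two on $\mathbb Z^2$, with small seed density $p$ and small immune density $q$, Gravner and McDonald [14] proved that the final density passes from near $0$ to near $1$ when $q$ is of order $p^2$. Their result does not say whether the passage is continuous.

The closest rigorous work is by Ding, Yang and Zhuang [9]. They prove that the *ground state* of the two-dimensional random-field Ising model has no global avalanche, using the quantitative forms [2, 8] of the Aizenman–Wehr theorem [1]. For the hysteresis dynamics at weak disorder, they prove that most spins flip near an explicit field. They ask whether a global avalanche occurs, and note that the answer is known only at large disorder. The equilibrium arguments do not transfer, because a cascade ends in a metastable state rather than an energy minimizer.

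### 1.2 Results

A *planar lattice* is the graph of a locally finite edge-to-edge tiling of the plane by convex polygons, invariant under a group $\Gamma$ of isometries that contains:

* two linearly independent translations;
* the reflection in the vertical axis;
* the rotation about the origin by $90^\circ$ or by $120^\circ$.

Each vertex $v$ has a *rule* $\omega_v$, a nondecreasing function from sets of neighbours of $v$ to $\{0,1\}$. For any set $K$, we write $\omega_v(K)$ for its value on the neighbours of $v$ that lie in $K$. A vertex is a *seed* if $\omega_v\equiv1$ and *immune* if $\omega_v\equiv0$.

Start with no active vertices. Repeatedly activate every vertex whose rule equals $1$ on the current active set. Let $A$ be the set of vertices eventually activated.

A law $\mu$ of the rules is *admissible* if:

* the rules are independent and their joint law is $\Gamma$-invariant;
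* the law of each rule is positively associated for the pointwise order;
* each vertex is immune with positive probability.

Admissible laws form a subset of a finite-dimensional space, and continuity refers to that topology. Association is automatic for threshold rules $\omega_v(K)=\mathbf 1\{v\text{ has at least }k_v\text{ neighbours in }K\}$, because these are totally ordered. It also holds if each neighbour is heard independently with a fixed probability. So both the diffusion and the threshold mechanisms of [6] are included.

A *fort* is a finite set $F$ with $\omega_v(F^c)=0$ for all $v\in F$ (compare [3] and the cohesive sets of [20]). A fort stays inactive even if everything outside it is activated. Let $A^+\supseteq A$ be the set of vertices that lie in no fort.

**Theorem 1 (positive seed density).** *Let $\mu$ be admissible, with every vertex a seed with positive probability. Then $A=A^+$ almost surely: every inactive vertex lies in a finite fort. For each vertex $v$, the function $\mu'\mapsto\mathbb P_{\mu'}(v\in A)$ is continuous at $\mu$.*

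For laws without seeds, let $\langle S\rangle$ be the final active set when the process starts from a finite active set $S$.

**Theorem 2 (finitely many seeds).** *Every admissible law without seeds is of exactly one of two types.*

* *Subcritical: almost surely $A^+=\varnothing$ and every $\langle S\rangle$ is finite.*
* *Supercritical: $A^+$ has positive density, some $\langle S\rangle$ is infinite with positive probability, and almost surely every infinite $\langle S\rangle$ differs from $A^+$ in finitely many vertices.*

*Among admissible laws without seeds, the supercritical ones form an open set. The cascade probability $\mathbb P_\mu(|\langle S\rangle|=\infty)$ and the cascade density $\mathbb P_\mu(v\in A^+)$ are continuous in $\mu$.*

In the zero-temperature random-field Ising evolution, let $(h_v)$ be independent standard Gaussians and let $\lambda>0$ be the disorder. All spins start at minus, and the field $M$ increases from $-\infty$ to $\infty$. A spin with $j$ plus neighbours flips to plus once $2j-\deg v+M+\lambda h_v\ge0$. An *avalanche* is a connected component of the set of spins that flip at one value of $M$.

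**Corollary 3.** *On every planar lattice and for every $\lambda>0$:*

1. *The magnetization is continuous in $M$.*
2. *Almost surely all avalanches, at all values of $M$, are finite.*
3. *On the torus made of $n\times n$ fundamental domains, the largest fraction of spins that flip at one value of $M$ tends to $0$ in probability.*

Section 8 gives a tree-like network with the same degree and clustering coefficient as the kagome lattice on which the density does jump. So those two statistics do not determine whether tipping points exist.

### 1.3 Method

The difficulty is cooperation: several sources together may activate much more than they do separately. Planarity lets us suppress cooperation among $m$ connected sources, of any size, by making at most $m^2$ vertices immune (Lemma 5). Hence, if influence comes from infinity, small droplets have long-range influence.

We then study *walls*, which are oriented dual paths that a cascade cannot cross. A wall must pass through any chain of influential droplets that runs across it. This lets us join walls into long barriers with boundedly many holes (Lemma 7). We place the holes just beyond the droplets' range of influence and obtain a contradiction, unless walls are rare. Rare walls are handled by renormalization.

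Lowest crossings and reflections are classical in percolation [16]. Joining crossings at a well-chosen smaller scale is inspired by [17, 24], and joining them by local modification by [11]. We use no Russo–Seymour–Welsh theorem.

## 2. Preliminaries

Put a new, always immune vertex at the centroid of each face and join it to the vertices of that face. The old rules ignore the new vertices, so $A$, $A^+$ and $\langle S\rangle$ are unchanged. From now on the vertex set $V$, adjacency and connectivity refer to this triangulation.

Let $\mathcal L$ be the lattice of translation vectors of $\Gamma$. Rescale so that every triangle has diameter at most $1$ and every point is within distance $1$ of $\mathcal L$.

Let $B_r(x)$ be the closed disc of radius $r$ about $x$, or the set of vertices in it. The *droplet* $D_r(x)$ consists of the vertices of all triangles meeting that disc. It is connected, and $B_r(x)\subseteq D_r(x)\subseteq B_{r+1}(x)$. We omit $x$ when $x=0$. We write $\overline T$ for a set $T$ together with its neighbours.

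Fix an admissible law, and let $q>0$ be the least probability that a vertex is immune. Products of associated laws are associated [12], so decreasing events are positively correlated, as are increasing events. We call this the Harris inequality. By independence, $\mathcal L$-invariant events have probability $0$ or $1$.

**Influence sets.** Note that $\omega_v(A)=1$ if and only if $v\in A$. Given $S,\Omega\subseteq V$, start with $K=S$ and repeatedly add every $v\in\Omega$ that is adjacent to $K$ and has $\omega_v(A\cup K)=1$. Call the result $C_\Omega(S)$, and put $C=C_V$.

The set $C_\Omega(S)$ is increasing in $\Omega$, $S$ and $\omega$, and each of its components meets $S$. Moreover,

$$v\in\Omega\setminus C_\Omega(S)\text{ adjacent to }C_\Omega(S)\ \Longrightarrow\ \omega_v(A\cup C_\Omega(S))=0\text{ and }v\notin A.\tag{1}$$

Let $\omega^Z$ be $\omega$ with the vertices of $Z$ made immune. Making vertices outside $A$ immune does not change $A$. If they also lie outside $C_\Omega(S)$, it does not change $C_\Omega(S)$.

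**Lemma 4.** *Let $E,E'$ be events, and let $Z$ be a random set of at most $m$ vertices, defined on $E$. Suppose that for each $\omega\in E$, the configuration $\omega'=\omega^{Z(\omega)}$ lies in $E\cap E'$ and satisfies $Z(\omega')=Z(\omega)$. Then $\mathbb P(E')\ge q^m\mathbb P(E)$.*

*Proof.* Fix a set $Z_0$ and put $G=E\cap E'\cap\{Z=Z_0\}$. The event $\{\omega^{Z_0}\in G\}$ contains $E\cap\{Z=Z_0\}$ and is independent of the rules on $Z_0$. Hence $\mathbb P(G)\ge q^m\mathbb P(E,Z=Z_0)$. Sum over $Z_0$. ∎

**Cycles.** Let $\Pi$ be a convex closed curve surrounding $B_{10}$, cut into $m$ arcs. We will use the following fact.

> **(C)** There is a cycle of the triangulation surrounding the origin whose vertex set splits into at most $m$ disjoint paths, each within distance $1$ of its own arc of $\Pi$.

To see this, push $\Pi$ onto the edges inside each triangle, obtaining a closed path that winds once around the origin. While this path repeats a vertex, split it there and keep a part with nonzero winding number. The surviving vertices keep their cyclic order, which gives the splitting.

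If $\Omega$ contains all vertices inside a cycle $\mathcal C$, then

$$\text{every vertex of }A^+\setminus A\text{ inside }\mathcal C\text{ belongs to }C_\Omega(\mathcal C).\tag{2}$$

Indeed, the vertices inside $\mathcal C$ that are not in $A\cup C_\Omega(\mathcal C)$ form a fort. For those adjacent to $C_\Omega(\mathcal C)$ this follows from (1), and for the others from $\omega_v(A)=0$.

## 3. Planarity limits cooperation

**Lemma 5.** *Let $S_1,\dots,S_m$ be disjoint finite connected sets with union $S$. Let $\Omega$ be finite, and let $T$ be connected and nonempty. Then*

$$\mathbb P\big(C_\Omega(S)\cap T=\varnothing\big)\ \ge\ q^{m^2}\prod_{j=1}^m\mathbb P\big(C_{\Omega\setminus S}(S_j)\cap\overline T=\varnothing\big).$$

*Proof.* Grow the sources one at a time, treating earlier growth as an obstacle:

$$K_j=C_{\Omega\setminus(S\cup K_1\cup\dots\cup K_{j-1})}(S_j),\qquad K=\bigcup_jK_j.$$

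The sets $K_j$ are disjoint and connected, and $K_j\subseteq C_{\Omega\setminus S}(S_j)$. By the Harris inequality, the event $E=\{K\cap\overline T=\varnothing\}$ has probability at least the product in the statement.

Call a vertex of $\Omega\setminus K$ *contested* if it is adjacent to two different sets $K_j$. On $E$, delete $K$ and the contested vertices, and let $U$ be the remaining component that contains $T$. Let $Z$ be the set of contested vertices adjacent to $U$.

If three vertices of $Z$ were adjacent to the same two sets $K_i$ and $K_j$, contracting $K_i$, $K_j$ and $U$ would give a $K_{3,3}$ minor. So planarity gives $|Z|\le2\binom m2\le m^2$.

By (1), $Z$ is disjoint from $A\cup K$. Making $Z$ immune therefore preserves $A$, every $K_j$, the event $E$ and the set $Z$.

We claim that in $\omega^Z$ the set $C_\Omega(S)$ avoids $U\cup Z$. The set $S$ avoids it, and no vertex of $Z$ is ever added. Suppose $v$ is a first vertex of $U$ to be added. Its previously included neighbours lie in $K$. Since $v$ is not contested, they lie in a single $K_j$. Then $v$ is adjacent to $K_j$ and $\omega_v(A\cup K_j)=1$, contrary to (1).

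This proves the claim, and Lemma 4 finishes the proof. ∎

## 4. Walls

### 4.1 Definitions

An *arrow* is an ordered pair $(u,v)$ of adjacent vertices, with *tail* $u$ and *head* $v$. We identify it with the step from one triangle to another that crosses the edge $uv$ with $v$ on the left.

A *walk* is a sequence of consecutive steps, drawn through centroids of triangles and midpoints of edges. It is *simple* if it repeats no triangle. A *loop* is a closed walk that is otherwise simple. We use the standard duality fact:

> **(D)** If $U$ and $V\setminus U$ are nonempty and connected, the arrows from $V\setminus U$ to $U$ form a single loop or a single bi-infinite simple walk, which separates the two sets.

A set $\mathcal F$ of arrows is *safe outside* $X\subseteq V$ if every head $v\notin X$ of an arrow of $\mathcal F$ satisfies

$$\omega_v\big(A\cup\{u:(u,v)\in\mathcal F\}\big)=0.$$

Such heads are not in $A$. Safety is a decreasing event and passes to subsets of $\mathcal F$.

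A *wall* is a walk whose set of arrows is safe outside $\varnothing$. Let $W_n$ be the event that some wall has all its triangles in $B_{10n}$ and has endpoints at distance at least $n$.

### 4.2 Crossings

A *frame* is a rectangle $(a,b)\times[c,d]$ together with finitely many disjoint droplets inside it, called *holes*. We require $b-a>10$, and that no vertex has abscissa $a$ or $b$. The *strip* of the frame is $(a,b)\times\mathbb R$.

A *crossing* is a simple walk such that:

* its first triangle has a vertex to the left of the strip, and its last has a vertex to the right;
* all its other triangles lie in the strip;
* all its triangles lie in $\mathbb R\times[c,d]$.

Any walk with the first and third properties contains a crossing: erase loops, then trim both ends. The frame is *crossed* if some crossing is safe outside the holes. We call such a crossing *safe*.

Extend the two ends of a crossing $\gamma$ straight to the outside vertices of its end triangles. The resulting curve cuts the strip into a lower side $\gamma^-$ and an upper side $\gamma^+$. The arrows of $\gamma$ are exactly the arrows from $\gamma^-$ to $\gamma^+$.

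**Lemma 6.** *Suppose a frame is crossed.*

1. *There is a lowest safe crossing $\gamma$, meaning that $\gamma^-$ is contained in the lower side of every safe crossing.*
2. *Making one head of $\gamma$ outside the holes immune does not change $\gamma$.*
3. *If $S\subseteq\gamma^-$, and $\Omega$ lies in the strip and avoids the holes, then $C_\Omega(S)\subseteq\gamma^-$.*

*Proof.* We use one observation. If two crossings satisfy $\alpha^-\subseteq\beta^-$ and $v$ is a head of both, then every arrow of $\alpha$ into $v$ is an arrow of $\beta$.

(1) The lower envelope of two safe crossings is a crossing made of their arrows, with lower side contained in both lower sides. By the observation it is safe. There are finitely many crossings, so a lowest safe one exists.

(2) Let $z$ be that head. Since $z\notin A$, the set $A$ is unchanged and $\gamma$ stays safe. The new lowest crossing $\alpha$ has $\alpha^-\subseteq\gamma^-$. By the observation, any constraint of $\alpha$ at $z$ held before the change. Its other constraints are unaffected. So $\alpha$ was already safe, and $\alpha=\gamma$.

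(3) A vertex $v\in\Omega\cap\gamma^+$ adjacent to $\gamma^-$ is a head of $\gamma$, and safety gives $\omega_v(A\cup\gamma^-)=0$. ∎

### 4.3 Long crossings with few holes

For $w\in\mathcal L$, define the probability that a droplet fails to influence its translate:

$$f_r(w)=\mathbb P\big(C_{B_{6|w|}(w)}(D_r)\cap D_r(w)=\varnothing\big).$$

It is invariant under the rotation and the reflection fixed in Section 1.2.

**Lemma 7.** *For each $\varepsilon\in(0,1)$ there are $\eta,\pi\in(0,1)$, depending only on $\varepsilon$ and $q$, with the following property. Suppose that*

$$r\ge100,\qquad w\in\mathcal L,\qquad N=|w|\ge100r,\qquad f_r(w)\le\eta,\qquad\mathbb P(W_{200N})\ge\varepsilon.$$

*Put $H=2019N$. Then some frame $(a,b)\times[-H,H]$ with $b-a\ge40H$ is crossed with probability at least $\pi$. It has fewer than $2^{19}$ holes, each of the form $D_r(x)$ with $x\in\mathcal L$.*

*Proof.* Set

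$$L=10^4,\qquad\pi_0=\frac{\varepsilon}{500},\qquad\pi_{j+1}=q\Big(\frac{\pi_j}4\Big)^{2^{L+1}},\qquad\pi=\pi_{19},\qquad\eta=\frac{\pi}{2L}.$$

For $0\le j\le19$ we construct a frame $Q_j$, crossed with probability at least $\pi_j$, that has:

* vertical range $[-H_j,H_j]$, where $H_j=(2000+j)N$;
* width at least $48(3/2)^jN$;
* $2^j-1$ holes, whose centres are at least $20N$ from both vertical sides.

Since $48(3/2)^{19}>40\cdot2019$, the frame $Q_{19}$ proves the lemma.

*The first frame.* Some power of the rotation brings any given vector within $60^\circ$ of any given direction. So with probability at least $\varepsilon/4$, a wall in $B_{2000N}$ ends at least $100N$ to the right of its start.

For $|i|\le50$, choose a strip with left side within $1$ of abscissa $40Ni$, width between $48N$ and $49N$, and no vertex on its boundary. Such a wall crosses one of these $101$ strips. One of them therefore gives $Q_0$.

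Now suppose that $Q=Q_j$ has been constructed, with strip $(a,b)\times\mathbb R$ and $j<19$.

*Step 1: a chain of droplets.* Rotate $w$ so that its vertical component is at least $N/2$. Let $\bar w$ be its reflection in the vertical axis. Choose $x_0\in\mathcal L$ within $1$ of $(b-10N,-H_j-N)$, and define $x_1,\dots,x_L$ by adding $w$ and $\bar w$ alternately.

Every $x_i$ has abscissa in $[b-12N,b-8N]$. So the discs $B_{6N}(x_i)$ lie in the strip and avoid the holes. The droplet $D_r(x_0)$ lies below the rectangle and $D_r(x_L)$ lies above it.

Let $G$ be the event that $C_{B_{6N}(x_i)}(D_r(x_{i-1}))$ meets $D_r(x_i)$ for all $1\le i\le L$. Then $\mathbb P(G^c)\le L\eta$.

If $Q$ is crossed, let $\gamma$ be its lowest safe crossing and put

$$I=\min\{i:D_r(x_i)\not\subseteq\gamma^-\}\in\{1,\dots,L\}.$$

Otherwise put $I=\infty$. By Lemma 6(1), each event $\{I\le t\}$ is decreasing.

On $G\cap\{I=t\}$ we have $D_r(x_{t-1})\subseteq\gamma^-$, so $D_r(x_t)$ meets $\gamma^-$ by Lemma 6(3). It also meets $\gamma^+$, and it is connected. Hence

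$$\text{on }G\cap\{I=t\},\ \gamma\text{ has a head in }D_r(x_t).\tag{3}$$

*Step 2: two crossings through the same droplet.* Put $F(t)=\mathbb P(I\le t)$. Then $F(0)=0$ and $F(L)\ge\pi_j$. Let $t\in\{1,\dots,L\}$ be the largest index with $F(t-1)\le F(t)^2/4$. For $t<s\le L$ we have $F(s-1)/4>(F(s)/4)^2$, so

$$F(t)\ge4(\pi_j/4)^{2^L}.$$

Let $\sigma\in\Gamma$ be the reflection in the vertical line through $x_t$. Reflecting a crossing and reversing its direction gives a crossing of $\sigma Q$, and sends each arrow $(u,v)$ to $(\sigma u,\sigma v)$.

Define $\gamma',I',G'$ in the same configuration $\omega$, using the reflected frame and the reflected chain. Then $I'$ has the law of $I$. By the Harris inequality,

$$\mathbb P(I=I'=t)\ge F(t)^2-2F(t-1)\ge F(t)^2/2.$$

Let $E$ be the event that $\gamma$ and $\gamma'$ exist and both have a head in $D_r(x_t)=\sigma D_r(x_t)$. By (3),

$$\mathbb P(E)\ge F(t)^2/2-2L\eta\ge\pi_{j+1}/q.$$

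*Step 3: joining the crossings.* Let $Q_{j+1}$ extend from the left side of $Q$ to the right side of $\sigma Q$, with vertical range $[-H_{j+1},H_{j+1}]$. Its holes are those of $Q$, those of $\sigma Q$, and $D_r(x_t)$.

Its width is at least $2(b-a-12N)\ge\frac32(b-a)$. The holes are disjoint, and their centres are at least $20N$ from the vertical sides. Since $E$ is nonempty, $D_r(x_t)$ meets the rectangle of $Q$. So all triangles touching it lie in the new rectangle.

On $E$, follow $\gamma$ until its first arrow whose head $z$ lies in $D_r(x_t)$ or is a head of $\gamma'$. Let $\gamma_0$ be the part of $\gamma$ before this arrow. Put $Y=D_r(x_t)$ if $z\in D_r(x_t)$, and $Y=\{z\}$ otherwise.

The walk $\gamma_0$ ends in a triangle touching $Y$, and $\gamma'$ visits such a triangle. Any two triangles touching the connected set $Y$ are joined by a walk with all heads in $Y$: turn counterclockwise around successive vertices of $Y$. So we can follow $\gamma_0$, then such a walk, and then $\gamma'$ to its end.

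Put $Z=\varnothing$ if $z$ lies in a hole of $Q_{j+1}$, and $Z=\{z\}$ otherwise. In the second case $z\notin A$, and $z$ is a head of both $\gamma$ and $\gamma'$.

The walks $\gamma_0$ and $\gamma'$ have no common head. Hence in $\omega^Z$ the combined walk is safe outside the holes, and $Q_{j+1}$ is crossed. By Lemma 6(2), passing to $\omega^Z$ changes neither $\gamma$ nor $\gamma'$, and hence neither $E$ nor $Z$. Lemma 4 shows that $Q_{j+1}$ is crossed with probability at least $q\mathbb P(E)\ge\pi_{j+1}$. ∎

## 5. When walls occur at all scales

**Proposition 8.** *If $\liminf_{n\to\infty}\mathbb P(W_n)>0$, then almost surely $A=A^+$ and $C(S)$ is finite for every finite $S$.*

*Proof.* Choose $\varepsilon$ with $\mathbb P(W_n)\ge\varepsilon$ for all large $n$, and take $\eta,\pi$ from Lemma 7. If the conclusion fails, the zero–one law gives at least one of the following as $k\to\infty$:

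* **(a)** $\delta(k):=\mathbb P\big(D_k\cap(A^+\setminus A)=\varnothing\big)\to0$;
* **(b)** $\delta'(k):=\mathbb P\big(|C(D_k)|<\infty\big)\to0$.

We rule out both. By monotonicity and translation invariance, for $x\in\mathcal L$ and $\Omega\subseteq B_{5|x|}$,

$$\mathbb P\big(C_\Omega(D_r(x))\cap D_r=\varnothing\big)\ge f_r(-x),\qquad\mathbb P\big(C_\Omega(D_r)\cap D_r(x)=\varnothing\big)\ge f_r(x).\tag{4}$$

**Step 1: droplets have long-range influence.** We show that for all large $r$ the set

$$X_r=\{w\in\mathcal L:\ |w|\ge100r,\ f_r(w)\le\eta\}$$

is nonempty. Cut the circle of radius $150r$ about the origin into $m=2000$ equal arcs. Choose $x_j\in\mathcal L$ within $1$ of the midpoint of the $j$th arc. Every vertex within $1$ of that arc lies in $D_r(x_j)$. Put $\Omega=B_{200r}$.

In case (a), take the cycle $\mathcal C$ given by (C). Apply Lemma 5 to its paths, with $T=D_{r/2}$. With (2) and (4), this gives

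$$\delta(r/2)\ge\mathbb P\big(C_\Omega(\mathcal C)\cap D_{r/2}=\varnothing\big)\ge q^{m^2}\prod_jf_r(-x_j).$$

In case (b), suppose the connected set $C_\Omega(D_r)$ misses every $D_r(x_j)$. Then it stays inside the circle, and so equals $C(D_r)$. The Harris inequality and (4) give

$$\delta'(r)\ge\prod_jf_r(x_j).$$

In either case the smallest factor tends to $0$, so $X_r\ne\varnothing$ for large $r$.

**Step 2: choice of scales.** We claim that there is $\eta_0\in(0,1)$, and there are triples $(r,k,w)$ with $k$ arbitrarily large, such that $r\ge100$, $w\in X_r$, $|w|\ge100k$, and

$$\mathbb P\big(C_\Omega(D_r(x))\cap D_k=\varnothing\big)\ge\eta_0,\qquad\mathbb P\big(C_\Omega(D_k)\cap D_r(x)=\varnothing\big)\ge\eta_0\tag{5}$$

whenever $x\in\mathcal L$, $|x|>|w|$ and $\Omega\subseteq B_{5|x|}$.

Suppose first that $X_r$ is finite for every $r\ge100$. Take $k=r$ large and $w\in X_r$ of maximal norm. By maximality and (4), the bounds (5) hold with $\eta_0=\eta$.

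Otherwise fix $r\ge100$ with $X_r$ infinite. Take $w\in X_r$ of large norm and $k=|w|/100$. Both events in (5) occur if all vertices of $\overline{D_r(x)}$ are immune. So we can take $\eta_0=q^{|\overline{D_r}|}/2$. This proves the claim.

For such a triple with $k$ large, apply Lemma 7. Put $H=2019|w|$ and $\Omega=B_{15H}$, and now let $m=2^{19}$. The constants $q,\pi,\eta_0,m$ do not depend on the triple.

**Step 3: case (a) is impossible.** Translate the frame by a vector of $\mathcal L$ so that its centre is within $1$ of $(0,-5H)$. Its strip contains $\Omega$. Each hole $D_r(x)$ has $|x|\ge3H$, so (5) applies to it.

Let $P\subseteq\Omega$ be any path at heights at most $-7H+1$. It avoids the holes. If the frame is crossed, then $P\subseteq\gamma^-$ and $D_k\subseteq\gamma^+$. By Lemma 6(3), the influence set of $P$ in $\Omega$ minus the holes then misses $D_k$.

Apply Lemma 5 with $P$ and the holes as sources, and with $T=D_{k/2}$. By the first bound in (5),

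$$\mathbb P\big(C_\Omega(P)\cap D_{k/2}=\varnothing\big)\ge c_1:=q^{m^2}\pi\eta_0^m.\tag{6}$$

The horizontal line at height $-7H$ and its rotations bound a square or an equilateral triangle contained in $B_{14H}$. By (C), there is a cycle $\mathcal C$ around $D_k$ made of at most four paths, each within $1$ of one side. By symmetry, (6) holds for each of these paths. A second application of Lemma 5, together with (2), gives

$$\delta(k/4)\ge\mathbb P\big(C_\Omega(\mathcal C)\cap D_{k/4}=\varnothing\big)\ge q^{16}c_1^4.$$

Since $k$ is arbitrarily large, this contradicts (a).

**Step 4: case (b) is impossible.** Translate the frame so that its centre is within $1$ of $(0,5H)$ instead. By the Harris inequality and the second bound in (5), with probability at least $\pi\eta_0^m$ the frame is crossed and $C_\Omega(D_k)$ misses every hole.

On this event, removing the holes from $\Omega$ does not change $C_\Omega(D_k)$. By Lemma 6(3), the set $C_\Omega(D_k)$ then lies at heights at most $6H+1$.

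This last event is decreasing. So it and all its rotations hold together with probability at least $(\pi\eta_0^m)^4$. In that case $C_\Omega(D_k)\subseteq B_{12H+2}$ has no neighbour outside $\Omega$, and therefore equals $C(D_k)$. Hence $\delta'(k)\ge(\pi\eta_0^m)^4$, contradicting (b). ∎

## 6. When walls are rare at some large scale

**Proposition 9.** *Suppose that $\liminf_n\mathbb P_\mu(W_n)=0$ and that $V\setminus A$ almost surely has an infinite component. Then there are $c_0,C_0>0$ such that every admissible law in some neighbourhood of $\mu$ has the following property.*

> **(E)** *Almost surely there is no bi-infinite simple wall. For each vertex $v$ and each $s$, the probability that $v$ is surrounded by a wall loop of diameter at least $s$ is at most $C_0e^{-c_0s}$.*

*Proof.* Take $n\ge100$. For $y\in\mathcal L$, let $A_y\subseteq A$ be the final active set when all vertices outside $B_{5n}(y)$ are made immune.

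Call $y$ *bad* if some walk goes from $B_n(y)$ to the outside of $B_{2n}(y)$, has all its triangles in $B_{2n+3}(y)$, and satisfies the definition of a wall with $A_y$ in place of $A$. This event depends only on the rules in $B_{5n}(y)$. We claim that

$$\mathbb P(0\text{ is bad})\le\mathbb P(W_n)+\mathbb P(\text{no infinite component of }V\setminus A\text{ meets }B_{3n}).\tag{7}$$

Suppose that $0$ is bad and that an infinite component of $V\setminus A$ meets $B_{3n}$. If $A_0$ and $A$ agree on $B_{3n}$, the walk is a wall and $W_n$ occurs.

Otherwise, let $K$ be the component of $A$ containing a vertex of $B_{3n}\cap(A\setminus A_0)$. Each component of $A$ is activated without help from the others, so $K\not\subseteq B_{5n}$. Let $U$ be the component of $V\setminus K$ containing the given infinite inactive component.

Both $U$ and $V\setminus U$ are connected. The arrows from $V\setminus U$ to $U$ have tails in $A$ and heads outside $A$. By (D), they form a wall.

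Both $U$ and $V\setminus U$ meet the connected set $D_{3n}$. Both also meet the connected set of vertices of triangles not contained in $B_{5n}$. So the wall has an arrow within each of these two sets. A piece of it crosses the annulus between them, and $W_n$ occurs. This proves (7).

By (7), for any $\varepsilon_0>0$ we can fix $n$ with $\mathbb P_\mu(0\text{ is bad})<\varepsilon_0$. This probability is a polynomial in the law, so the inequality holds in a neighbourhood of $\mu$.

Let $\mathcal Y$ be a maximal $n/2$-separated subset of $\mathcal L$. Every point of the plane is within $n$ of $\mathcal Y$. Every disc of radius $10n$ contains at most $\Delta$ points of $\mathcal Y$, for an absolute constant $\Delta$.

Since $A_y\subseteq A$, a wall that visits $B_n(y)$ and later leaves $B_{2n}(y)$ makes $y$ bad. So a wall that starts at a given triangle and reaches distance $s$ yields a sequence of at least $\ell=\lfloor s/(3n)\rfloor-3$ distinct bad points of $\mathcal Y$. The first is within $n$ of the start, and consecutive ones are within $3n$ of each other.

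There are at most $\Delta^\ell$ such sequences of length $\ell$. Each contains at least $\ell/\Delta$ points at mutual distances greater than $10n$, and these are bad independently. The probability of such a wall is therefore at most $(\Delta\varepsilon_0^{1/\Delta})^\ell$. With $\varepsilon_0=(2\Delta)^{-\Delta}$ this is $2^{-\ell}$.

This excludes bi-infinite simple walls. A loop of diameter $d$ around $v$ lies within distance $d$ of $v$, and it reaches distance at least $d/2$ from each of its points. A union bound over $\lfloor d\rfloor$ and the starting triangle gives the rest of (E). ∎

## 7. Proofs of the main results

The event $\{v\in A\}$ is an increasing union of events that depend on finitely many rules. So are $\{v\notin A^+\}$ and, for laws without seeds, $\{|\langle S\rangle|<\infty\}$. Consequently:

> **(S)** As functions of the law, $\mathbb P(v\in A)$ is lower semicontinuous and $\mathbb P(v\in A^+)$ is upper semicontinuous. Among laws without seeds, $\mathbb P(|\langle S\rangle|=\infty)$ is upper semicontinuous.

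### Proof of Theorem 1

If all components of $V\setminus A$ are almost surely finite, each is a fort, and $A=A^+$.

Otherwise $V\setminus A$ almost surely has an infinite component. We show that $\liminf_n\mathbb P(W_n)>0$. If not, (E) holds.

Fix a vertex $o$ of the original lattice. For large $s$, with positive probability there is no bi-infinite simple wall and no wall loop of diameter at least $s$ around $o$. This event is increasing. By the Harris inequality, with positive probability it occurs together with the event that a fixed path of the original lattice, starting at $o$ and of diameter greater than $s$, consists of seeds.

Let $K$ be the component of $A$ containing that path, and let $U$ be an infinite component of $V\setminus K$. By (D), the arrows from $V\setminus U$ to $U$ form a wall. It is either bi-infinite or a loop surrounding $K$. Both are excluded, which is a contradiction.

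Thus Proposition 8 applies, and $A=A^+$. The component of $A$ containing an active vertex $v$ lies in $C(\{v\})$, so Proposition 8 also gives, almost surely,

$$V\setminus A\text{ has an infinite component}\ \Longrightarrow\ A\text{ has none}.\tag{8}$$

Finally, $\mathbb P_{\mu'}(v\in A)\le\mathbb P_{\mu'}(v\in A^+)$ for all $\mu'$, with equality at $\mu$. By (S), both sides are continuous at $\mu$. ∎

### Proof of Theorem 2

Without seeds, $A=\varnothing$ and $\langle S\rangle=C(S)$. If $\liminf_n\mathbb P(W_n)>0$, the law is subcritical by Proposition 8. Both functions in the theorem vanish at such a law, so by (S) they are continuous there.

Otherwise (E) holds uniformly near $\mu$, by Proposition 9. We show that (E) implies supercriticality. This also proves openness.

Let $F$ be finite and connected, and apply (D) to the infinite component of $V\setminus F$. This gives a loop surrounding $F$. If $F$ is a component of $C(S)$, the loop is a wall when its arrows point away from $F$. If $F$ is a fort, it is a wall when they point into $F$. By (E),

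$$\mathbb P\big(v\text{ lies in a connected fort, or a finite component of }C(S),\text{ of diameter}\ge s\big)\le C_0e^{-c_0s}.\tag{9}$$

In particular $C(D_s)$ is infinite with positive probability for large $s$. The added face vertices influence nobody, so the same holds for the original vertices of $D_s$ alone.

Components of forts and finite unions of forts are forts. So by (9), every component of $V\setminus A^+$ is almost surely finite, and is a fort. A fort disjoint from $S$ is disjoint from $C(S)$. Hence $C(S)\setminus A^+$ is finite.

If $C(S)$ is infinite, it has an infinite component $K$. For each component $U$ of $V\setminus K$, the arrows from $V\setminus U$ to $U$ form a wall. By (E) it is a loop, and $U$ is its finite side. So all components of $V\setminus C(S)$ are finite, and hence are forts. Thus $A^+\subseteq C(S)$.

Every infinite cascade therefore differs from $A^+$ in finitely many vertices. In particular $A^+$ is nonempty with positive probability, and by ergodicity it has positive density.

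By (9), near $\mu$ the functions $\mathbb P(v\notin A^+)$ and $\mathbb P(|C(S)|<\infty)$ are uniform limits of probabilities of events depending on finitely many rules. So they are continuous at $\mu$. ∎

### Proof of Corollary 3

By monotonicity, the set $A_M$ of plus spins at field $M$ is the final active set for the threshold rules at that field. Their law is admissible, is continuous in $M$, and makes each vertex a seed with positive probability. By Theorem 1, the density $\rho(M)$ of $A_M$ is continuous. This proves (1).

Let $M_c$ be the supremum of those $M$ for which $V\setminus A_M$ almost surely has an infinite component. By (8), almost surely $A_M$ has only finite components for all rational $M<M_c$. Likewise $V\setminus A_M$ has only finite components for all rational $M>M_c$. Every avalanche at a field other than $M_c$ lies in one of these components. By continuity, almost surely no spin flips exactly at the deterministic value $M_c$. This proves (2).

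For (3), fix $M$ and a radius $s$. On a large torus, the indicator that $v$ is plus is at least the indicator that $v$ is activated using only vertices within distance $s$. It is at most the indicator that $v$ lies in no fort contained in $B_s(v)$.

The spatial averages of both local indicators have variance tending to $0$. By Theorem 1, their means tend to $\rho(M)$ as $s\to\infty$. So the fraction of plus spins converges to $\rho(M)$ in probability.

That fraction is nondecreasing in $M$, and $\rho$ is continuous with limits $0$ and $1$ at $\mp\infty$. The convergence is therefore uniform in $M$, and the largest jump tends to $0$ in probability. ∎

## 8. The same clustering, with a tipping point

Let $\mathbb T$ be the infinite connected graph in which every vertex lies in two edge-disjoint triangles, every edge lies in a triangle, and there are no other cycles. It is the local limit of a standard clustered random network [21]. Like the kagome lattice, it has degree $4$ and clustering coefficient $1/3$.

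Give each vertex threshold $0$, $2$ or $\infty$ with probabilities $p$, $s=1-p-q$ and $q$. On the kagome lattice, Theorem 1 shows that the final density is continuous in $p\in(0,1-q)$ for every $q>0$.

**Proposition 10.** *On $\mathbb T$, for all small $q>0$, the final density is discontinuous at some $p\in(0,1-q)$.*

*Proof.* Remove one of the two triangles at a vertex. Let $x$ be the probability that the vertex is then activated. Let $y$ be that probability when it is given one extra active neighbour. The usual tree recursion gives

$$y=p+s(2x-x^2),\qquad x=p+s(2xy-x^2).$$

Substituting for $y$ writes the second equation as $x=\Phi(x)$, and $x=x(p)$ is its least solution in $[0,1]$. Hence $\Phi'(x(p))\le1$. Also $x(p)\ge p$, and $x(p)\le2p$ for small $p$.

If $x(p)$ were continuous, it would equal $1/2$ at some $p$. Since $\Phi(1/2)\ge1/2+p/2-O(q)$, this forces $p=O(q)$. At $p=q=0$ we have $\Phi(x)=3x^2-2x^3$. So $\Phi'(1/2)=3/2+O(q)>1$, a contradiction.

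Thus $x(p)$ jumps. The final density is $p+s\big(1-(1-b)^2+(a-b)^2\big)$, where $a=2x-x^2$ and $b=2xy-x^2$. This is continuous in $(p,x)$ and strictly increasing in $x$, so the density jumps too. ∎

**What remains open.** The proof gives no modulus of continuity. It does not identify critical exponents, so it proves only the continuity part of the conjecture in [13]. It uses planarity and symmetry, and does not cover nonplanar finite-range networks or the three-dimensional case of the question in [9].

## References

1. M. Aizenman, J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. *Comm. Math. Phys.* 130 (1990).
2. M. Aizenman, M. Harel, R. Peled. Exponential decay of correlations in the 2D random field Ising model. *J. Stat. Phys.* 180 (2020).
3. J. Balogh, Y. Peres, G. Pete. Bootstrap percolation on infinite trees and non-amenable groups. *Combin. Probab. Comput.* 15 (2006).
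4. J. Balogh, B. Pittel. Bootstrap percolation on the random regular graph. *Random Structures Algorithms* 30 (2007).
5. G. Bizhani, M. Paczuski, P. Grassberger. Discontinuous percolation transitions in epidemic processes, surface depinning in random media and Hamiltonian random graphs. arXiv:1202.3136.
6. E. Coupechoux, M. Lelarge. How clustering affects epidemics in random networks. arXiv:1202.4974.
7. D. Dhar, P. Shukla, J. P. Sethna. Zero-temperature hysteresis in the random-field Ising model on a Bethe lattice. *J. Phys. A* 30 (1997).
8. J. Ding, J. Xia. Exponential decay of correlations in the two-dimensional random field Ising model. *Invent. Math.* 224 (2021).
9. J. Ding, P. Yang, Z. Zhuang. Dynamical random field Ising model at zero temperature. arXiv:2410.20457.
10. B. Drossel, K. Dahmen. Depinning of a domain wall in the 2d random-field Ising model. *Eur. Phys. J. B* 3 (1998).
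11. H. Duminil-Copin, V. Sidoravicius, V. Tassion. Absence of infinite cluster for critical Bernoulli percolation on slabs. *Comm. Pure Appl. Math.* 69 (2016).
12. J. Esary, F. Proschan, D. Walkup. Association of random variables, with applications. *Ann. Math. Statist.* 38 (1967).
13. P. Grassberger. Universality of critically pinned interfaces in 2-dimensional isotropic random media. arXiv:1711.02904.
14. J. Gravner, E. McDonald. Bootstrap percolation in a polluted environment. *J. Stat. Phys.* 87 (1997).
15. L. X. Hayden, A. Raju, J. P. Sethna. Unusual scaling for two-dimensional avalanches. *Phys. Rev. Research* 1, 033060 (2019).
16. H. Kesten. *Percolation Theory for Mathematicians.* Birkhäuser, 1982.
17. L. Köhler-Schindler, V. Tassion. Crossing probabilities for planar percolation. arXiv:2011.04618.
18. M. Lelarge. Diffusion and cascading behavior in random networks. *Games Econom. Behav.* 75 (2012).
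19. J. C. Miller. Complex contagions and hybrid phase transitions in unclustered and clustered random networks. arXiv:1501.01585.
20. S. Morris. Contagion. *Rev. Econom. Stud.* 67 (2000).
21. M. E. J. Newman. Random graphs with clustering. *Phys. Rev. Lett.* 103, 058701 (2009).
22. J. P. Sethna, K. Dahmen, S. Kartha, J. A. Krumhansl, B. W. Roberts, J. D. Shore. Hysteresis and hierarchies. *Phys. Rev. Lett.* 70, 3347 (1993).
23. D. Spasojević, S. Janićević, M. Knežević. Numerical evidence for critical behavior of the two-dimensional nonequilibrium zero-temperature random field Ising model. *Phys. Rev. Lett.* 106, 175701 (2011).
24. V. Tassion. Crossing probabilities for Voronoi percolation. *Ann. Probab.* 44 (2016).
25. D. Thongjaomayum, P. Shukla. Effect of coordination number on nonequilibrium critical point. arXiv:1306.1371.
26. D. J. Watts. A simple model of global cascades on random networks. *Proc. Natl. Acad. Sci. USA* 99 (2002).
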